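\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\SLE}{\mathrm{SLE}}

\title{Conformally invariant sandpile dynamics\\ on the continuum spanning tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Abelian sandpile on the cable graph of the square lattice, in a smooth simply connected domain, has a conformally invariant scaling limit as a dynamical system. The limiting state is the continuum uniform spanning tree. Adding a grain at a point is a deterministic, invertible, measure-preserving transformation of this tree, and these transformations commute. The odometers of successive avalanches converge jointly. Their level sets, the waves, are distributed according to the loop measure of Kassel and Kenyon. The same limit is obtained for the usual sandpile on a square grid with finely subdivided edges.

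The proof expresses an avalanche as a shortest-path problem on the tree. The balls of this problem are compared with a second growth process which uses only macroscopic branches.
\end{abstract}

\tableofcontents

\section{Introduction}

The Abelian sandpile \cite{BTW,Dh} consists of a set of recurrent states and of an abelian group acting on them, generated by the operations of adding a grain and toppling. The states are in bijection with spanning trees \cite{MD}, and in two dimensions the uniform spanning tree has a conformally invariant scaling limit \cite{Sc,LSW}. This paper is about the scaling limit of the \emph{action}: the avalanches, and what they do to the tree.

An avalanche decomposes into waves, and a single wave is one component of a two-component spanning forest \cite{IKP}. Its boundary is the cycle of a cycle-rooted spanning tree of the dual graph. Kassel and Kenyon \cite{KK} constructed scaling limits of such cycles (see also \cite{BD}), and asked whether their loop measures can be used to study the scaling limit of waves. The law of one wave, however, gives neither the joint law of the waves of an avalanche nor the state which the avalanche leaves behind.

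We obtain both for the sandpile on the \emph{cable graph}, in which each lattice edge is a continuous segment. This is the model whose group is the tropical Jacobian \cite{MZ,ABKS}. It is also the limit of the usual sandpile when every edge is subdivided into $k\to\infty$ pieces. A state is a spanning tree together with one point, a \emph{hole} in the sand, on each edge outside the tree. The \emph{odometer} of an avalanche records the amount of toppling at each point. Informally, our result is the following.

\begin{theorem*}[see Theorem \ref{main}]
As the mesh tends to zero, the trees and odometers produced by any finite sequence of grain additions converge jointly. In the limit, the odometer and the new tree are measurable functions of the old continuum tree. The resulting maps define a measure-preserving, conformally covariant action of the free abelian group generated by the points of the domain.
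\end{theorem*}

In particular the positions of the holes, on which the avalanche depends at any positive mesh, have no influence in the limit. Neither has the microscopic structure of the tree.

The theorem applies to the usual sandpile on the grid of mesh $\delta$ with edges subdivided into $k\gg\delta^{-2}$ pieces. It does \emph{not} apply to the unsubdivided lattice, which behaves differently. There, Bou-Rabee \cite{Bo} recently proved that avalanches stay finite in infinite volume, following inequalities for critical exponents in \cite{BHJ}. On the cable graph a typical avalanche is macroscopic. Our limit is also of a different kind from the deterministic limit of a large pile of sand in \cite{PS}. We know of no published scaling limit for complete avalanches started in the bulk of a stationary planar sandpile.

The proof has three steps. First, the odometer is the passage time of a directed first-passage problem on the old tree, and the new tree is its tree of geodesics. Second, the balls of this problem lower the Green function at mean rate exactly one. We build a second growth process, from macroscopic branches only, with asymptotically the same rate. The two boundaries almost never coincide, so the \emph{union} of the two processes has rate one too, and this forces them to agree. Third, we recover the geodesics from the balls and the passage times.

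The balls grow by attaching loop-erased excursions at a Poisson rate. They are thus a lattice analogue of the conformal growth of $\SLE_2$ excursions of Pete and Wu \cite{PW}, which is related to the explorations of \cite{WW}. We do not use those constructions. To compose two avalanches one needs more than the law of the growth: one needs the growth and its geodesics to be functions of the continuum tree.

Section \ref{algorithm} contains the exact statements, valid on any metric graph. Section \ref{growth} introduces the two growth processes. Section \ref{scaling} proves the main theorem. Section \ref{properties} identifies the waves with the loops of \cite{KK}, and Section \ref{questions} lists open problems.

\section{A shortest-path algorithm for avalanches}\label{algorithm}

\subsection{Sandpiles on metric graphs}

Let $\Gamma$ be a finite connected metric graph with $g$ independent cycles. The conductance of a segment is the inverse of its length. For a finite union $A$ of points and closed segments, $G_A$ is the Green function with zero boundary values on $A$, and $X_A$ is the point where random walk first hits $A$. We write $\Gamma/A$ for $\Gamma$ with $A$ contracted to a point. We subdivide edges whenever convenient.

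A \emph{configuration} is a set $\omega$ of $g$ points in the interiors of edges, called holes, such that $\Gamma\setminus\omega$ is connected and has no cycle. The edges without holes form a spanning tree. A \emph{uniform} configuration is one sampled from normalized Lebesgue measure. Its tree has probability proportional to the product of its conductances.

For a continuous piecewise linear function $u$ with integer slopes, let $\Delta u$ be the divisor whose coefficient at $p$ is the sum of the outgoing slopes of $u$ at $p$. Two divisors are equivalent if they differ by some $\Delta u$. Configurations and their limits are known as break divisors. We use the following results of \cite{MZ,ABKS}.
\begin{itemize}
\item Each class of degree $g$ contains exactly one break divisor. The uniform measure corresponds to Haar measure on the torus of these classes.
\item If $\Gamma$ is oriented so that every point has a directed path to $b$, then $b+\sum_p(\mathrm{outdeg}(p)-1)\,p$ is a break divisor.
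\end{itemize}
Fix a \emph{root} $a$ and a \emph{target} $b$. For almost every $\omega$ there are therefore a unique configuration $\omega'$ and a unique $u$ with $u(b)=0$ such that
\begin{equation}\label{avalanche}
\omega'=\omega-a+b-\Delta u .
\end{equation}
This is the avalanche caused by adding a grain at $a$ when the sink is $b$, and $u$ is its odometer. Its \emph{waves} are the sets $\{u>t\}$, $t\geq0$. The maps $\omega\mapsto\omega'$ are translations of a torus, so they commute and preserve the uniform measure. Exchanging $a$ and $b$ gives the inverse map. Pairing \eqref{avalanche} with $G_b(\cdot,p)$ and taking expectations gives Dhar's formula \cite{Dh},
\begin{equation}\label{dhar}
\E\, u(p)=G_b(a,p).
\end{equation}

\subsection{The algorithm}

Orient $\Gamma\setminus\omega$ towards $a$. The oriented path from $p$ to $a$ is the \emph{branch} $\beta(p)$. The \emph{cost} of a path in $\Gamma$ is the length it travels against the orientation. Crossing a hole is free. A \emph{geodesic} is a simple path of least cost.

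\begin{lemma}\label{fpp}
The odometer $u(p)$ is the least cost of a path from $p$ to $b$. The geodesic from a vertex to $b$ is unique, and is the path to $b$ in $\Gamma\setminus\omega'$. If $\mathrm{cost}'$ denotes the cost for $\omega'$ with root $b$, then for every path $\gamma$ from $p$ to $q$,
\begin{equation}\label{reduced}
\mathrm{cost}'(\gamma)=\mathrm{cost}(\gamma)+u(q)-u(p).
\end{equation}
\end{lemma}

\begin{proof}
For the given orientation, $\sum_p(\mathrm{outdeg}(p)-1)p=\omega-a$. Define $u$ to be the least cost. It is piecewise linear, with slope $0$ or $1$ in the direction of the orientation. Reverse the segments of slope $1$. This changes the out-degrees by $-\Delta u$.

Checking the two slopes separately shows that the length travelled by $\gamma$ against the new orientation is the right side of \eqref{reduced}. So the geodesics to $b$ are the paths which follow the new orientation. In particular every point has a directed path to $b$, hence $\omega-a+b-\Delta u$ is a break divisor and equals $\omega'$.

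The new orientation has the same out-degrees as the orientation of $\Gamma\setminus\omega'$ towards $b$. Two such orientations differ by reversing directed cycles. The second has none, so they agree.
\end{proof}

\subsection{Stopping sets}

We explore a uniform configuration, starting from $\{a\}$, by two kinds of moves. We may add the branch of a point. We may also advance boundary points of the explored set along their edges; when one of them meets a hole, we add the branch on the far side of the hole. The moves may depend on what has been seen and on independent randomness. The explored set at a stopping time is called a \emph{stopping set}.

Given the exploration up to a stopping set $A$, the remaining holes form a uniform configuration of $\Gamma/A$. Indeed, a configuration of $A$ extends to one of $\Gamma$ precisely by a configuration of $\Gamma/A$, and Lebesgue measure is a product measure. By Wilson's algorithm \cite{Wi}, the next branch, up to $A$, is a loop-erased random walk (LERW).

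\begin{lemma}\label{onebranch}
Given a stopping set $A$, for any points $y,z$,
$$\E\, G_{A\cup\beta(z)}(y,y)=G_A(y,y)-G_A(y,z).$$
\end{lemma}

\begin{proof}
Assume $y\notin A$. Let $Z(B)$ be the weighted number of spanning forests rooted at $B$, so that $G_B(y,y)=Z(B\cup y)/Z(B)$ for $y\notin B$. A path $\gamma$ from $z$ to $A$, of weight $w(\gamma)$, has probability $w(\gamma)Z(A\cup\gamma)/Z(A)$. The expectation is therefore
$$\sum_{\gamma\not\ni y}\frac{w(\gamma)Z(A\cup\gamma\cup y)}{Z(A)}
=G_A(y,y)\,\P_z(X_{A\cup y}\neq y)=G_A(y,y)-G_A(y,z).\qedhere$$
\end{proof}

Put $\tau_A=\min_A u$. When $b\notin A$, let $\sigma_A$ be the geodesic from $A$ to $b$ in $\Gamma/A$.

\begin{lemma}\label{hybrid}
Condition on the exploration up to a stopping set $A\not\ni b$. Then $\E\,\tau_A=G_A(b,b)$, and $\sigma_A$ is the reversal of a LERW from $b$ to $A$. Moreover $\sigma_A$ is a path of a uniform configuration $\omega_A$ of $\Gamma/A$ with the following property. For a vertex $z$, the path of $\omega_A$ from $z$ to $A\cup\sigma_A$ ends on $\sigma_A\setminus A$ if $u(z)<\tau_A$. Otherwise it coincides with $\beta(z)$ up to $A$.
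\end{lemma}

\begin{proof}
Let $\omega_A$ result from the avalanche on $\Gamma/A$ with root $A$ and target $b$. It is uniform. By Lemma \ref{fpp} its paths to $b$ are the geodesics, and the odometer is $\min(u,\tau_A)$. The first two claims follow from \eqref{dhar} and Wilson's algorithm.

If $u(z)<\tau_A$, the geodesic from $z$ avoids $A$. Otherwise $\beta(z)$ followed by $\sigma_A$ has the least possible cost $\tau_A$, so it is the geodesic from $z$.
\end{proof}

\section{Two growth processes on the tree}\label{growth}

\subsection{The lattice}

Let $D\subset\C$ be the interior of a smooth Jordan curve. Form $\Gamma_\delta$ from $\delta\Z^2$ by identifying the vertices outside $D$ to a sink $\partial$ and deleting the loops so created. Each edge has length $1$ as a segment of the metric graph, and is drawn with length $\delta$. Points of $D$ are rounded to the nearest vertex other than $\partial$.

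Distances, diameters and balls $B(p,r)$ are Euclidean. Neighbourhoods $N_\eps(\cdot)$ and the Hausdorff distance $d_H$ are taken in the sphere $\hat D=\overline D/\partial D$ with its quotient metric. The mesh is always small compared with the other scales, and the constants $c,C>0$ depend only on $D$.

The \emph{excursion measure} of a set $A$ is the reversible measure on walks which leave $A$ and are stopped on returning. It is normalized so that the excursions from $A$ which reach $A'$ have mass equal to the effective conductance between $A$ and $A'$.

Consider the annulus with centre $p$ and radii $r,R$, where $\delta\le r\le R/4$. A set \emph{crosses} it if it contains a connected planar set meeting both boundary circles. For this purpose we adjoin $\C\setminus D$ to any set containing $\partial$. We use the following standard consequences of the Beurling estimate and the Nash-Williams inequality \cite{LL,LP}.

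\begin{enumerate}
\item[(W1)] If $A$ crosses the annulus, a walk from $B(p,r)$ leaves $B(p,R)$ before hitting $A\cup\partial$ with probability at most $\min(C\sqrt{r/R},\,1-c)$.
\item[(W2)] The conductance between two disjoint sets crossing the annulus is at least $c\log(R/r)$. If $\partial\in A$ or $B(p,R)\subset D$, the excursions from $A$ which start on one side of the annulus and reach the other have mass at most $C$.
\item[(W3)] If $B(p,R)\subset D\setminus A$ and a connected set $L\supset A$ meets $B(p,r)$, then $G_A(p,p)-G_L(p,p)\ge c\log(R/r)$.
\item[(W4)] If $A\not\ni\partial$ is connected and has diameter at least $\ell$, then $G_A(\partial,\partial)\le C\log(C/\ell)$. For fixed $\ell$, $G_A(\partial,\partial)$ tends to $0$ uniformly with $\delta+\dist(A,\partial D)$.
\end{enumerate}

Let $Y_\eps$ be an $\eps/100$-net of $D$ with at most $C\eps^{-2}$ points. Suppose that $A\subset L$ are connected and $L\not\subset N_\eps(A)$. Then $L$ has a point at distance at least $\eps/8$ from $A\cup\partial D$, so (W3) gives
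\begin{equation}\label{net}
\sum_{y\in Y_\eps}\bigl(G_A(y,y)-G_L(y,y)\bigr)\ge c .
\end{equation}

From now on we fix distinct points $o,x\in D$. We take $(a,b)=(o,\partial)$, which adds a grain at $o$, or $(a,b)=(\partial,o)$, which removes one. Statements concern both cases unless we say otherwise. Put $S=\beta(x)$ and $\tau=u(x)$.

\subsection{The ball growth}

Let $K_t=K_t(x)$ be the set of points which can be reached from $x$ at cost at most $t$. Then $K_0=S$. All boundary points of $K_t$, which we call \emph{tips}, advance at unit speed, and a tip which meets a hole adds the branch beyond it. Thus $K_t$ is a stopping set and $\tau_{K_t}=(\tau-t)_+$. For $t<\tau$, the path $\sigma_{K_t}$ is what remains of the geodesic from $x$ to $b$ after cost $t$ has been spent.

We will run this growth while other branches are being revealed.

\begin{lemma}\label{drift}
Let $L\supset K_t$ be the set explored so far. The ball growth decreases $G_L(y,y)$ at mean rate $\P_y(X_L\in K_t)$, for each vertex $y\notin L$. It adds a branch landing on a given set $F\subset L\setminus K_t$ at a rate equal to the mass of the excursions from $L$ which start on $K_t$ and end on $F$.
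\end{lemma}

\begin{proof}
For each tip on the boundary of $L$, let $p_h$ be the point at distance $h$ ahead of it. Two of these short segments contain holes with probability $O(h^2)$. Hence, to first order in $h$, the effect of running the growth for time $h$ is the sum over tips of the effect of adding $\beta(p_h)$.

By Lemma \ref{onebranch} the mean decrease of $G_L(y,y)$ is $\sum G_L(y,p_h)+o(h)$. Each term is $h$ times the probability that the walk from $y$ hits $L$ at that tip. The probability of landing on $F$ is $\sum\P_{p_h}(X_L\in F)+o(h)$, and this sum is $h$ times the stated mass.
\end{proof}

With $L=K_t$, Lemma \ref{drift}, \eqref{net} and Markov's inequality give, for every stopping time $t$,
\begin{equation}\label{speed}
\P\bigl(K_{t+\kappa}\not\subset N_\eps(K_t)\bigr)\le C\eps^{-2}\kappa .
\end{equation}
Lemma \ref{drift} and (W3) also show that for fixed $t$ and $y\in D\setminus\{x,a\}$, the distance from $y$ to $K_t$ is bounded below in probability, uniformly in $\delta$.

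Although $K_t$ moves slowly as a set, the next lemma shows that its boundary is renewed quickly. This is the step which depends most on dimension two.

\begin{lemma}\label{sojourn}
Fix $t>0$ and $y\in D\setminus\{x,a\}$. Let $X_s$ be the first point of $K_s$ on $\beta(y)$. Then
$$\lim_{\rho\to0}\ \limsup_{\delta\to0}\ \E\sup_\alpha\Leb\{s\le t: X_s\in\alpha\}=0,$$
where $\alpha$ ranges over the planar arcs of $\beta(y)$ of diameter at most $\rho$.
\end{lemma}

\begin{proof}
Fix $\eta>0$ and $\eps<|x-o|/2$. Call a time $s$ \emph{good} if $\dist(y,K_s\cup\partial D)\ge\eps$, and either $\partial\in K_s$ or $\dist(K_s,\partial D)\ge\eps$. The expected measure of the other times in $[0,t]$ tends to $0$ with $\eps$. For the first condition we have just seen this. For the second, once $K_s$ is within $\eps$ of $\partial D$, the mean time until it contains $\partial$ is small by Lemma \ref{hybrid} and (W4).

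Condition on $K_s$, with $s$ good, and on $\beta(y)$. Let $\beta^*$ be the part of $\beta(y)$ from $y$ to its last point before $X_s$ at distance $2\rho$ from $X_s$. The rest of $\beta(y)\setminus K_s$ lies in $B=B(X_s,2\rho)$. Put $F=\beta^*\setminus B(X_s,\sqrt\rho)$.

Consider a later time at which the growing set $K$ has not met $\beta^*$. Both $K$ and $F$ cross the annulus around $X_s$ with radii $\sqrt\rho$ and $\eps$. By (W2), the excursions from $K$ to $F$ have mass at least $c\log(\eps/\sqrt\rho)$. By (W2) applied to their reversals, those which meet $B$ have mass at most $C$. Every other one first hits $\beta(y)\setminus K$ in $\beta^*$. Lemma \ref{drift} now gives
$$\P(s\text{ is good},\ K_{s+\eta}\cap\beta^*=\emptyset)\le\exp\bigl(-\eta\,(c\log(\eps/\sqrt\rho)-C)\bigr).$$

The point $X_s$ moves monotonically along $\beta(y)$, so $\{s: X_s\in\alpha\}$ is an interval. If it contains $s$ and $s+\eta$, then $K_{s+\eta}\cap\beta^*=\emptyset$. Its length is thus at most $\eta$ plus the measure of the set of $s$ which are not good or satisfy this event. This bound does not involve $\alpha$. Let $\rho\to0$, and then $\eps,\eta\to0$.
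\end{proof}

\subsection{The rain growth}

Let $m$ be a smooth positive function on $\overline D$. For a vertex $z\ne\partial$, let $m_z$ be the integral of $m$ over the points rounded to $z$. Run the walk with jump rates equal to the conductances, and kill it at rate $m_z$ at $z$. Let $\varphi_A(p)$ be the probability that the walk from $p$ hits $A$ before it is killed. The sink is an ordinary vertex for this walk.

Let \emph{drops} $(t,z,\xi)$ form a Poisson process on $[0,\infty)\times D\times[0,1]$ with intensity $m(z)\,dt\,dz\,d\xi$, independent of $\omega$. Start from $J_0=S$. A drop is \emph{accepted} if $\xi\le\varphi_{J_{t-}}(z)$, and then $J_t=J_{t-}\cup\beta(z)$. This process does not use the holes.

Off $J$ we have $\Delta\varphi_J(z)=m_z\varphi_J(z)$. So if $L\supset J$ is the set explored so far, Lemma \ref{onebranch} shows that the rain decreases $G_L(y,y)$ at mean rate
\begin{equation}\label{raindrift}
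\sum_z G_L(y,z)\,m_z\,\varphi_J(z)=\E_y\,\varphi_J(X_L)-\varphi_J(y).
\end{equation}

By reversibility, $m_z\varphi_J(z)$ is the mass of the excursions from $J$ which are killed at $z$. An accepted drop followed by an independent walk back to $J$ can therefore be viewed as the end of an excursion from $J$. Covering $D$ by small balls and using (W2), we obtain the following bound.

\begin{enumerate}
\item[(W5)] Suppose that $\partial\in J$ or $\dist(J,\partial D)>2\eps$. The accepted drops which are at distance at least $\eps$ from $J$, or whose walk travels distance $2\eps$ before hitting $J$, arrive at rate at most $C\eps^{-2}$. (If $\partial\in J$, we regard $\partial D$ as part of $J$.)
\end{enumerate}

\section{Scaling limits}\label{scaling}

We state the main theorem in \ref{statement} and compare the two growth processes in \ref{comparison}. We deduce the convergence of odometers in \ref{odometers} and that of the new tree in \ref{newtree}. The proof is completed in \ref{conclusion}.

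\subsection{The continuum tree}\label{statement}

Let $T_\delta$ be the tree of a uniform configuration on $\Gamma_\delta$. It is the wired uniform spanning tree. Following Schramm, we regard it as the compact set of all its paths, with their endpoints, in $\hat D$. We use these facts from \cite[Theorems 1.6 and 11.1]{Sc} and \cite[Theorem 1.1 and Corollary 1.2]{LSW}.

\begin{enumerate}
\item[(T1)] $T_\delta$ converges in law to a compact set of paths $\T$, whose law is conformally invariant.
\item[(T2)] Two given points of $\hat D$ are almost surely joined by a unique path of $\T$, which is trivial if they coincide. The corresponding discrete paths converge to it uniformly up to reparametrization. The paths from a countable dense set to a given point determine $\T$.
\item[(T3)] Almost surely, every path of $\T$ with distinct endpoints is simple.
\end{enumerate}

Let $G_D$ be the Dirichlet Green function of $-\Delta$ in $D$.

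\begin{theorem}\label{main}
For each $o\in D$ there are measurable maps $\T\mapsto\A_o\T$ and $\T\mapsto U_o(\T)\in L^1(D)$, defined almost everywhere, with the following properties.
\begin{enumerate}
\item[(i)] Add grains successively at $o_1,\dots,o_n\in D$ to a uniform configuration on $\Gamma_\delta$. Let $u^j_\delta$ be the odometers and $T^j_\delta$ the trees. Then, as $\delta\to0$,
$$(T^0_\delta,u^1_\delta,T^1_\delta,\dots,u^n_\delta,T^n_\delta)\longrightarrow
\bigl(\T^0,U_{o_1}(\T^0),\T^1,\dots,U_{o_n}(\T^{n-1}),\T^n\bigr)$$
in law, where $\T^0=\T$ and $\T^j=\A_{o_j}\T^{j-1}$.
\item[(ii)] The maps $\A_o$ preserve the law of $\T$, are invertible, and commute. Moreover $\E\,U_o=G_D(o,\cdot)$ and
$$U_o+U_{o'}\circ\A_o=U_{o'}+U_o\circ\A_{o'}.$$
\item[(iii)] If $f$ is a conformal map from $D$ onto another smooth Jordan domain, then almost surely $\A_{f(o)}f(\T)=f(\A_o\T)$ and $U_{f(o)}(f(\T))\circ f=U_o(\T)$.
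\item[(iv)] Subdivide each edge of $\Gamma_\delta$ into $k$ edges, with $k\delta^2\to\infty$. Then \emph{(i)} also holds for the usual stationary sandpile on this graph. The odometers are the numbers of topplings divided by $k$, and the trees consist of the edges of $\Gamma_\delta$ along which all heights are maximal.
\end{enumerate}
\end{theorem}

Say that random variables $Y_\delta$ in a Polish space \emph{converge with the tree} if $(T_\delta,Y_\delta)\to(\T,F(\T))$ in law for some measurable $F$. Equivalently, $Y_\delta\to F(\T)$ in probability in any coupling in which $T_\delta\to\T$ almost surely. We work in such a coupling, and use the same rain for all $\delta$.

For a quantity depending on $m$ and $\delta$, write $Q\approx0$ if $\limsup_{\delta\to0}|Q|$ tends to $0$ as $\min m\to\infty$. For a random quantity, $Q\approx0$ means $\E\min(|Q|,1)\approx0$.

\begin{lemma}\label{cauchy}
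Let $Y_\delta$ be a function of the configuration. Suppose that for each $m$ there are variables $Y^m_\delta$ which converge in probability to a given function of $\T$ and the rain, and that $\dist(Y_\delta,Y^m_\delta)\approx0$. Then $Y_\delta$ converges with the tree.
\end{lemma}

\begin{proof}
The $Y_\delta$ are Cauchy in probability. Their limit $Y$ is the limit of the given functions along any sequence with $\min m\to\infty$, so it is a function of $\T$ and the rains. The pair $(\T,Y)$ is independent of the rains, so $Y$ is a function of $\T$ alone.
\end{proof}

\begin{lemma}\label{rainlimit}
For fixed $m$ and $t$, the set $J_t$ and the list of drops accepted up to time $t$ converge in probability to functions of $\T$ and the rain. These functions are conformally covariant, if $m(z)\,dz$ is transported as a measure.
\end{lemma}

\begin{proof}
There are finitely many drops, and their branches converge by (T2). The marks $\xi$ have a density. By induction it is therefore enough to show that $\varphi_{A_\delta}$ converges locally uniformly when a finite union of branches $A_\delta$ converges to $A$.

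By (W1), two paths to $\partial$ are unlikely to merge very near $\partial D$. So with probability tending to one, $A_\delta$ contains $\partial$ if and only if $A$ does. The functions $\varphi_{A_\delta}$ are equicontinuous, by interior regularity and (W1). Any limit $\varphi$ solves $\Delta\varphi=m\varphi$ in $D\setminus A$, equals $1$ on $A$, and is constant on $\partial D$. The constant is $1$ if $\partial\in A$. Otherwise the total flux of $\varphi$ through $\partial D$ vanishes, as one sees by summing the discrete equation outside a contour which surrounds $A$.

By the maximum principle this problem has a unique solution. It is conformally covariant.
\end{proof}

\subsection{Comparison of the two growths}\label{comparison}

\begin{prop}\label{compare}
Fix $t>0$ and put $M_t=K_t\cup J_t$. For every $y\in D\setminus\{x,a\}$,
\begin{equation}\label{greenclose}
\E\bigl[G_{K_t}(y,y)-G_{M_t}(y,y)\bigr]\approx0,\qquad
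\E\bigl[G_{J_t}(y,y)-G_{M_t}(y,y)\bigr]\approx0 .
\end{equation}
Consequently $d_H(K_t,J_t)\approx0$, and $K_t$ converges with the tree.
\end{prop}

\begin{proof}
The last sentence follows from \eqref{greenclose}, \eqref{net} and Lemmas \ref{cauchy} and \ref{rainlimit}. To prove \eqref{greenclose}, put $\Lambda(A)=G_S(y,y)-G_A(y,y)$, an increasing function of $A$. Note that for fixed $\rho>0$ we have $\varphi_A(p)\approx0$, uniformly over $A$ and $p$ with $\dist(p,A\cup\partial D)\ge\rho$.

\emph{Each process has rate one.} By Lemma \ref{drift} and \eqref{raindrift},
$$\E\Lambda(K_t)=\int_0^t\P(y\notin K_s)\,ds,\qquad
\E\Lambda(J_t)=\int_0^t\E\bigl[1-\varphi_{J_s}(y)\bigr]ds .$$
Both are at most $t$. By (W3), the distance from $y$ to either set is bounded below in probability, uniformly in $m$ and $\delta$. Hence
\begin{equation}\label{rateone}
\E\Lambda(K_t)-t\approx0,\qquad \E\Lambda(J_t)-t\approx0 .
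\end{equation}

\emph{The rate of the union.} Give the rain a head start $r\in[0,1]$, and then explore $L=K_s\cup J_{s+r}$ for $0\le s\le t$. By Lemma \ref{drift} and \eqref{raindrift}, $\Lambda(L)$ increases at mean rate at most
$$\P_y(X_L\in K_s)+\E_y\varphi_{J_{s+r}}(X_L)\le1+\E_y\bigl[\varphi_{J_{s+r}}(X_L);\,X_L\in K_s\bigr].$$
Given the exploration, the first point of $L$ on $\beta(y)$ has the law of $X_L$. With $X_s$ as in Lemma \ref{sojourn}, define
$$\psi(s,s')=\E\bigl[\varphi_{J_{s'}}(X_s);\ \beta(y)\text{ does not meet }J_{s'}\text{ strictly before }X_s\bigr].$$
We obtain
\begin{equation}\label{union}
\E\Lambda(M_t)\le\E\Lambda(K_t\cup J_{t+r})\le t+r+\int_0^t\psi(s,s+r)\,ds .
\end{equation}

\emph{The error term.} We claim that $I=\int_0^{t+1}\int_0^t\psi(s,s')\,ds\,ds'\approx0$. Take $\rho_1\ll\rho_2\ll\rho$ and fix $s'$.

The branch $\beta(y)$ is made of pieces of the paths from $y$ and from $a$ to $\partial$. By (W1), with probability $1-C\sqrt{\rho_2/\rho}$, its points within $\rho_2$ of $\partial D$ lie in two arcs of diameter at most $\rho$.

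Given $J_{s'}$, the part of $\beta(y)$ up to $J_{s'}$ is a LERW. Apply (W1) at the first time the underlying walk is within $\rho_1$ of $J_{s'}$ and at least $\rho_2$ from $\partial D$. With probability $1-C\sqrt{\rho_1/\rho_2}$, all points of the LERW with these two properties lie in a third arc of diameter at most $\rho$.

If $X_s$ is on this LERW and outside the three arcs, then $\dist(X_s,J_{s'}\cup\partial D)\ge\rho_1$, so $\varphi_{J_{s'}}(X_s)\approx0$. By Lemma \ref{sojourn}, the mean time spent by $X_s$ in the three arcs is small with $\rho$. These bounds are uniform in $s'$, which proves the claim.

The integral over $r\in[0,1]$ of the last term of \eqref{union} is at most $I$. So for some $r\le\sqrt I$ that term is at most $\sqrt I$, and $\E\Lambda(M_t)\le t+2\sqrt I$. Together with \eqref{rateone} this gives \eqref{greenclose}.
\end{proof}

\subsection{Convergence of odometers}\label{odometers}

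\begin{prop}\label{add}
If $(a,b)=(o,\partial)$, then $\tau=u(x)$ converges with the tree and is bounded in $L^2$.
\end{prop}

\begin{proof}
Let $\mathcal K_t$ be the limit of $K_t$, and let $U=\inf\{t\in\mathbb Q_+:\partial\in\mathcal K_t\}$. On the event $\partial\notin\mathcal K_t$ we have $\tau>t$ with probability tending to one. On the event $\partial\in\mathcal K_t$ we have $G_{K_t}(\partial,\partial)\to0$, by (W4). By Lemma \ref{hybrid} this is the conditional mean of $(\tau-t)_+$, which therefore tends to $0$ in probability on that event. Hence $\tau\to U$. Finally,
$$\E\tau^2=2\int_0^\infty\E\bigl[G_{K_t}(\partial,\partial);\,t<\tau\bigr]dt\le C\log(C/|x-o|)\,\E\tau .\qedhere$$
\end{proof}

When a grain is removed the target is a point, and passage times diverge like $\log(1/\delta)$. Only their differences converge.

\begin{prop}\label{remove}
If $(a,b)=(\partial,o)$, then $u(z)-u(x)$ converges with the tree for every $z\in D\setminus\{o\}$. Moreover the limit of $\dist(o,K_t)$ tends to $0$ almost surely as $t\to\infty$.
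\end{prop}

\begin{proof}
The function $u(o)-u$ is the odometer of the inverse avalanche, so the differences are tight by \eqref{dhar}. Fix a real number $r$. Let $L_t=K_t(x)\cup K_{t+r}(z)$ for $t\ge|r|$, and let $d_t=\dist(o,L_t\cup\partial D)$.

We first show that for $0<\theta<1/4$, the set $L_t$ jumps into $B(o,\theta d_t)$ at rate at least $c(\theta)>0$, as long as $\theta d_t\ge C\delta$. Let $V$ be the $\theta d_t/4$-neighbourhood of a segment from $o$ to a nearest point of $L_t\cup\partial D$. With probability at least $c(\theta)$, the walk from $o$ reaches $L_t$ inside $V$, and then so does $\beta(o)$. Reveal $\beta(o)$ and suppose this happens.

Let $B'$ be the ball of radius $d_t/10$ centred at distance $d_t/2$ from $o$, in the direction opposite to the segment. The excursions from $L_t$ which reach $B'$ without entering $V$ have mass at least $c$. Indeed their reversals need only go once around $o$ at distance about $3d_t/2$, and $L_t\cup(\C\setminus D)$ is connected. From $B'$, with probability at least $c(\theta)$, the walk enters $B(o,\theta d_t/2)$ before $V$ and then circles $o$ inside $B(o,\theta d_t)$, where it hits $\beta(o)$. Lemma \ref{drift} gives the stated rate.

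The same argument applies to $K_t(x)$ alone, and proves the second assertion.

The distances from $o$ to $K_t(x)\cup\partial D$ and to $K_{t+r}(z)\cup\partial D$ converge with the tree to two positive nonincreasing functions of $t$. By the rate bound, almost surely their minimum has a downward jump of ratio at most $\theta$. For almost every $r$, the two functions almost surely have no common discontinuity. For such $r$ there is thus almost surely a rational time at which one of them is less than $2\theta$ times the other.

Choose a finite set of rational times which contains such a time with probability at least $1-\theta$. Stop the discrete exploration at the first of these times at which one distance is less than $2\theta$ times the other. For all but countably many $\theta$, this time and the identity of the nearer set converge with the tree. By Lemma \ref{hybrid} and (W1), with conditional probability $1-C\sqrt\theta$ the geodesic $\sigma_{L_t}$ starts from the nearer set and not from the other.

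The passage times from the two sets to $o$ are $u(x)-t$ and $u(z)-t-r$. Letting $\theta\to0$, we conclude that the indicator of $\{u(z)-u(x)<r\}$ converges with the tree, for almost every $r$. With tightness, this proves the proposition.
\end{proof}

In both cases we also have, for fixed $s$,
\begin{equation}\label{times}
\tau_{J_s}-(\tau-s)_+\approx0 .
\end{equation}
Indeed, for $A=K_s$ or $A=J_s$, Lemma \ref{hybrid} shows that the nonnegative variable $\tau_A-\tau_{M_s}$ has the same mean as $G_A(b,b)-G_{M_s}(b,b)$. If $b=o$, apply \eqref{greenclose}. If $b=\partial$, the difference is at most
$$G_A(\partial,\partial)\max_{p\in M_s}\P_p(\text{hit }\partial\text{ before }A).$$
The first factor is bounded, and is small when $A$ is near $\partial D$, by (W4). Otherwise the second factor is small, by Proposition \ref{compare} and (W1).

\subsection{Convergence of the new tree}\label{newtree}

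Let $\sigma$ be the geodesic from $x$ to $b$. By Lemma \ref{fpp} it is a path of the new tree. Let $q_t$ be the endpoint of $\sigma_{K_t}$ on $K_t$ if $t<\tau$, and put $q_t=b$ otherwise. We first locate these points, and then fill in the arcs between them.

\begin{prop}\label{points}
For almost every $t>0$, the point $q_t$ converges with the tree.
\end{prop}

\begin{proof}
Let $Z$ be the position of the first drop $z$ accepted before time $t+1$ for which $u(z)<\tau-t$. Put $Z=b$ if there is none. By Fubini's theorem, almost every $t$ has the following two properties. The limit of $\tau$ (infinite if $b=o$) almost surely differs from $t$. For almost every $z$, so does the limit of $u(x)-u(z)$.

For such $t$, Lemma \ref{rainlimit} and Propositions \ref{add} and \ref{remove} show that $Z$ converges to a function of $\T$ and the rain. By Lemma \ref{cauchy} it remains to prove that $Z$ is close to $q_t$ in $\hat D$ when $m$ is large.

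If $\tau\le t$ then $Z=q_t=b$. Otherwise put $A=K_t$. We choose in turn $\rho$ small, $\eps\ll\rho$, $\kappa\ll\eps^2$, $m$ large and $\delta$ small. Outside an event of small probability the following hold.
\begin{itemize}
\item We have $\tau>t+\kappa$, and either $\partial\in A$ or $\dist(A,\partial D)>2\rho$.
\item We have $J_{t+\kappa}\subset N_\eps(A)$, by \eqref{speed} and Proposition \ref{compare}.
\item The drop $Z$ falls during $[t-\kappa,t+\kappa]$. This follows from \eqref{times}, because $\tau_{J_s}$ is the minimum of $u$ over $x$ and the drops accepted by time $s$.
\end{itemize}

Condition on $A$ and $\sigma_A$. Run the rain growth again, replacing the branch of each accepted drop by its path in $\omega_A$ to $A\cup\sigma_A$, continued by the old branch inside $A$. Stop at the first drop whose path ends on $\sigma_A\setminus A$. By Lemma \ref{hybrid}, this process agrees with $J$ until it stops, and the drop at which it stops is $Z$.

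Since $\omega_A$ is uniform, each new path is the loop erasure of an independent walk, stopped no later than when it hits $J$. Apply (W5) during $[t-\kappa,t+\kappa]$. Outside an event of probability $C\eps^{-2}\kappa$, the drop $Z$ is within $\eps$ of $J_{t+\kappa}$ and within $2\eps$ of $\sigma_A$.

So $\sigma_A$ has a point within $2\eps$ of $Z$ and within $4\eps$ of $A$. The reversal of $\sigma_A$ is a LERW to $A$. By (W1), with probability $1-C\sqrt{\eps/\rho}$, all its points within $4\eps$ of $A$ are within $\rho$ of $q_t$. Then $Z$ is within $\rho+2\eps$ of $q_t$.
\end{proof}

\begin{prop}\label{tree}
The tree of $\omega'$ converges with the tree.
\end{prop}

\begin{proof}
The tree of $\omega'$ has the law of $T_\delta$. By (T2), it suffices to show that in every subsequential joint limit, $\sigma$ is the same function of $\T$.

For $\eps>0$ define stopping times by $t_0=0$ and
$$t_{j+1}=\inf\{t>t_j:K_t\not\subset N_\eps(K_{t_j})\}.$$
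At most $C\eps^{-2}$ of them are finite. By \eqref{speed},
\begin{equation}\label{gaps}
\P(t_{j+1}-t_j\le\kappa\text{ for some }j)\le C\eps^{-4}\kappa .
\end{equation}

For $\eps\ll\rho<|x-o|$, let $H(\eps,\rho)$ be the event that for some $j$ the path $\sigma_{K_{t_j}}$ has an arc of diameter $\rho$ inside $N_{2\eps}(K_{t_j})$, at distance at least $\rho$ from $\partial D$. This path is a LERW to $K_{t_j}$, by Lemma \ref{hybrid}. To produce such an arc, the walk must survive $c\rho/\eps$ successive visits to $N_{2\eps}(K_{t_j})$, each at distance at least $20\eps$ from the previous one. By (W1),
\begin{equation}\label{hug}
\P(H(\eps,\rho))\le C\eps^{-2}e^{-c\rho/\eps}.
\end{equation}

Fix a countable dense set $Q$ of times to which Proposition \ref{points} applies. Pass to a subsequence and a coupling in which the following converge almost surely: both trees, the path $\sigma$, the sets $K_t$ and points $q_t$ for $t\in Q$, and the times $t_j\in[0,\infty]$ for each $\eps=1/n$. For the rest of the proof these letters denote the limits, and discrete objects carry a superscript $\delta$.

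Define $q_{t\pm}$ and the closed sets $K_{t\pm}$ by one-sided limits along $Q$, with $q_{0-}=x$ and $K_{0-}=\emptyset$. They are functions of $\T$. The points $q_t$ move monotonically along the simple path $\sigma$, and tend to $b$ as $t\to\infty$. For $b=o$ this last fact follows from Proposition \ref{remove}, Lemma \ref{hybrid} and (W1). It remains to determine, for each $t\ge0$ with $q_{t-}\ne q_{t+}$, the arc $\alpha_t$ of $\sigma$ between these points. Put
$$C_t=\overline{K_{t+}\setminus K_{t-}}.$$

\emph{The set $C_t$ is contained in a simple path.} By \eqref{gaps}, the finite limiting times $t_j$ are distinct for each $\eps$. Thus $C_0$ is the limit of $S$. For $t>0$, choose $t'<t<t''$ in $Q$ so close that for small $\delta$ the interval $[t',t'']$ contains at most one $t^\delta_j$. At that time the growth adds at most one branch $\beta^\delta$, so
$$K^\delta_{t''}\subset N_{3\eps}(K^\delta_{t'}\cup\beta^\delta).$$
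Let $\delta\to0$ and then $\eps\to0$. By compactness of $\T$, we get $K_{t+}\subset K_{t-}\cup\beta$ for a path $\beta$ of $\T$ ending at $a$. By (T2) and (T3), $\beta$ is simple or trivial.

\emph{The arc $\alpha_t$ is contained in $C_t$.} Clearly $\alpha_t\subset K_{t+}$. If the claim fails, then $K_{t-}$ contains a subarc of $\alpha_t$ of diameter $2\rho$, at distance at least $2\rho$ from $\partial D$, for some rational $\rho>0$. For every $\eps$, this subarc lies in $N_{\eps/2}(K_{t'})$ for some $t'<t$ in $Q$, and it comes after $q_{t'}$ on $\sigma$. Taking the last $t^\delta_j\le t'$, we see that $H(\eps,\rho)$ occurs for all small $\delta$. By \eqref{hug} and Fatou's lemma, the probability that this happens for every $\eps=1/n$ is zero.

Hence $\alpha_t$ is the only arc in $C_t$ from $q_{t-}$ to $q_{t+}$. This describes $\sigma$ in terms of $\T$, independently of the subsequence.
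\end{proof}

\subsection{Proof of the main statement}\label{conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
Take $(a,b)=(o,\partial)$. Proposition \ref{tree} defines $\A_o$. By Proposition \ref{add}, $u_\delta(x)$ converges in $L^1(\P)$ to a function $U_o(\T)(x)$ for each $x\ne o$. By \eqref{dhar} its mean is at most $C\log(C/|x-o|)$ and tends to $G_D(o,x)$. Dominated convergence gives $\E\|u_\delta-U_o\|_{L^1(D)}\to0$. This is (i) for $n=1$. Every intermediate configuration is uniform, and the limit of each step is a function of the preceding tree, so (i) follows for all $n$.

Proposition \ref{tree} with $(a,b)=(\partial,o)$ gives a second map. The two discrete operations are inverse to each other, so the same argument shows that this map is the inverse of $\A_o$. The other identities in (ii) hold for every $\delta$, by uniqueness in \eqref{avalanche}, and pass to the limit by (i).

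A conformal map between smooth Jordan domains extends to a diffeomorphism of their closures. It thus carries a sequence of densities with $\min m\to\infty$ to another such sequence. By Lemma \ref{rainlimit} and Proposition \ref{compare}, the limits of the sets $K_t$ are conformally covariant. The odometer, the points $q_t$ and the new tree were obtained from these sets and the rain by covariant rules. This proves (iii).

For (iv), encode a sandpile $\eta$ on the subdivided graph by the divisor $\deg-1-\eta$. By the burning test \cite{Dh}, every configuration whose holes are at subdivision vertices encodes a recurrent sandpile. Recurrent sandpiles are as numerous as spanning trees of the subdivided graph. So these configurations make up a fraction $(1-1/k)^g$ of them, which tends to $1$ because $g=O(\delta^{-2})$.

By stationarity, with probability tending to one the sandpiles before and after an avalanche are both of this form, say $\tilde\omega$ and $\tilde\omega'$. They satisfy \eqref{avalanche} with $u$ equal to the number of topplings divided by $k$: the coefficient of $\partial$ is $1$ because both have degree $g$. So Lemma \ref{fpp} applies to them.

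Couple $\tilde\omega$ with a uniform configuration $\omega$ having the same tree, so that corresponding holes are within $2/k$ along their edge. The two costs of any simple path between vertices of $\Gamma_\delta$ then differ by at most $\kappa=C/(k\delta^2)\to0$. The same bound holds for the odometers.

The path of $\tilde\omega'$ from $x$ to $\partial$ has $\omega$-cost at most $u(x)+2\kappa$. By \eqref{reduced} it has $\omega'$-cost at most $2\kappa$. By \eqref{speed}, applied to $\omega'$ with root $\partial$, it lies with high probability in any given neighbourhood of the path of $\omega'$ from $x$ to $\partial$. Their limits are simple paths with the same endpoints, one contained in the other, so they coincide. This proves (iv) for one avalanche, and the general case follows as before.
\end{proof}

\section{Properties of the limit}\label{properties}

\subsection{Waves and the loop measure of Kassel and Kenyon}

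A two-component spanning forest of $\Gamma_\delta$ is dual to a cycle-rooted spanning tree. The cycle surrounds the vertex set $W$ of the component not containing $\partial$. In a flat domain, the measure $\P^\delta_{LC^0}$ of \cite{KK} gives each cycle-rooted spanning tree a weight proportional to $|W|^2$, where $|\cdot|$ denotes area. We identify sets with their indicators in $L^1(D)$.

\begin{corollary}
For every bounded continuous function $F$ on $L^1(D)$,
$$\lim_{\delta\to0}\E^\delta_{LC^0}F(W)=\frac{1}{\iint G_D}\int_D do\ \E\int_0^\infty|\{U_o>t\}|\;F(\{U_o>t\})\,dt .$$
\end{corollary}

Thus the loop of \cite{KK} bounds an area-biased wave of an avalanche started at a uniform point. Theorem \ref{main} gives the joint limit of all these waves.

\begin{proof}
Let $V$ be a set of vertices containing $o$, and let $A$ be the union of their branches towards $o$. By Lemma \ref{hybrid},
$$\int_0^\infty\P(V\subset\{u>t\})\,dt=\E\,\tau_A=\E\, G_A(\partial,\partial).$$
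The computation in Lemma \ref{onebranch} shows that this equals the number of two-component forests with $V\subset W$, divided by the number $N$ of spanning trees. Inclusion--exclusion gives the cable version of the wave formula of \cite{IKP},
$$\E\int_0^{u(o)}F(\{u>t\})\,dt=\frac1N\sum_{\text{forests with }o\in W}F(W).$$
Replace $F(W)$ by $|W|F(W)$ and integrate over $o$. The right side becomes $N^{-1}\sum|W|^2F(W)$.

The functional $u\mapsto\int_0^\infty|\{u>t\}|\,F(\{u>t\})\,dt$ is continuous on nonnegative functions in $L^1(D)$, and is bounded by $\|F\|_\infty\|u\|_{L^1}$. So the left side converges, by the convergence in mean proved in Section \ref{conclusion}. Taking $F=1$ gives the normalization.
\end{proof}

\subsection{The action is not trivial}

\begin{prop}
For every $o\in D$, $\P(\A_o\T\ne\T)>0$.
\end{prop}

\begin{proof}
Take $(a,b)=(o,\partial)$ and reveal $S$ and $\pi=\beta(\partial)$. If $\tau>0$, the old path from $x$ to $\partial$ leaves $D$ at the end of $\pi$. Let $I$ be the part of $\partial D$ at distance at least $\operatorname{diam}(D)/4$ from that point.

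Let $\mu$ be the mass of the excursions from $S$ which avoid $\pi$ until they reach $\partial$ through $I$. It is bounded below in probability, because in the limit $\pi$ is a simple path avoiding $x$ and does not separate $x$ from $I$. By Lemma \ref{drift}, until time $\tau$ the ball growth jumps to $\partial$ through $I$ at rate at least $\mu$.

So the new path from $x$ leaves through $I$ with probability at least $\E[\mu\tau]$. This is bounded away from $0$, since $\E\tau\to G_D(o,x)$ and $\tau$ is bounded in $L^2$.
\end{proof}

\section{Questions}\label{questions}

\begin{enumerate}
\item How small can $k$ be in Theorem \ref{main}(iv)? The length of LERW suggests a threshold at $k=\delta^{-5/4}$. Do avalanches on the unsubdivided lattice, conditioned to be large, have a conformally invariant limit?

\item Is the action generated by the $\A_o$ free? Is it ergodic? For each $\delta$ it has pure point spectrum; what is its spectrum in the limit?

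\item Is the process of waves $\{U_o>t\}$ a conformal growth of $\SLE_2$ excursions in the sense of \cite{PW}, started from the first wave?

\item The continuum tree is encoded by a Gaussian free field through its winding. How does $\A_o$ act on that field?

\item Is there an analogous action on the cycle-rooted spanning forests of \cite{KK}, on a surface with a connection?

\item In three dimensions the conductance between two nearby curves behaves differently, and the proof of Lemma \ref{sojourn} does not carry over to the natural time scale. Do the holes then survive in the scaling limit?
\end{enumerate}

\begin{thebibliography}{ABKS14}

\bibitem[ABKS14]{ABKS} Y.~An, M.~Baker, G.~Kuperberg, F.~Shokrieh, \emph{Canonical representatives for divisor classes on tropical curves and the matrix-tree theorem}, Forum Math. Sigma 2 (2014), e24.

\bibitem[BTW87]{BTW} P.~Bak, C.~Tang, K.~Wiesenfeld, \emph{Self-organized criticality: an explanation of the $1/f$ noise}, Phys. Rev. Lett. 59 (1987), 381--384.

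\bibitem[BD16]{BD} S.~Benoist, J.~Dub\'edat, \emph{An $\SLE_2$ loop measure}, Ann. Inst. Henri Poincar\'e Probab. Stat. 52 (2016), 1406--1436.

\bibitem[BHJ17]{BHJ} S.~Bhupatiraju, J.~Hanson, A.~A.~J\'arai, \emph{Inequalities for critical exponents in $d$-dimensional sandpiles}, Electron. J. Probab. 22 (2017).

\bibitem[Bou26]{Bo} A.~Bou-Rabee, \emph{Sandpile avalanches in two dimensions are finite}, arXiv:2610.13940 (2026).

\bibitem[Dha90]{Dh} D.~Dhar, \emph{Self-organized critical state of sandpile automaton models}, Phys. Rev. Lett. 64 (1990), 1613--1616.

\bibitem[IKP94]{IKP} E.~V.~Ivashkevich, D.~V.~Ktitarev, V.~B.~Priezzhev, \emph{Waves of topplings in an Abelian sandpile}, Physica A 209 (1994), 347--360.

\bibitem[KK17]{KK} A.~Kassel, R.~Kenyon, \emph{Random curves on surfaces induced from the Laplacian determinant}, Ann. Probab. 45 (2017), 932--964. arXiv:1211.6974.

\bibitem[LL10]{LL} G.~F.~Lawler, V.~Limic, \emph{Random walk: a modern introduction}, Cambridge University Press, 2010.

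\bibitem[LSW04]{LSW} G.~F.~Lawler, O.~Schramm, W.~Werner, \emph{Conformal invariance of planar loop-erased random walks and uniform spanning trees}, Ann. Probab. 32 (2004), 939--995.

\bibitem[LP16]{LP} R.~Lyons, Y.~Peres, \emph{Probability on trees and networks}, Cambridge University Press, 2016.

\bibitem[MD92]{MD} S.~N.~Majumdar, D.~Dhar, \emph{Equivalence between the Abelian sandpile model and the $q\to0$ limit of the Potts model}, Physica A 185 (1992), 129--145.

\bibitem[MZ08]{MZ} G.~Mikhalkin, I.~Zharkov, \emph{Tropical curves, their Jacobians and theta functions}, in Curves and abelian varieties, Contemp. Math. 465 (2008), 203--230.

\bibitem[PS13]{PS} W.~Pegden, C.~K.~Smart, \emph{Convergence of the Abelian sandpile}, Duke Math. J. 162 (2013), 627--642.

\bibitem[PW18]{PW} G.~Pete, H.~Wu, \emph{A conformally invariant growth process of SLE excursions}, ALEA Lat. Am. J. Probab. Math. Stat. 15 (2018), 851--874.

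\bibitem[Sch00]{Sc} O.~Schramm, \emph{Scaling limits of loop-erased random walks and uniform spanning trees}, Israel J. Math. 118 (2000), 221--288.

\bibitem[WW13]{WW} W.~Werner, H.~Wu, \emph{On conformally invariant CLE explorations}, Comm. Math. Phys. 320 (2013), 637--661.

\bibitem[Wil96]{Wi} D.~B.~Wilson, \emph{Generating random spanning trees more quickly than the cover time}, Proc. 28th ACM Symposium on the Theory of Computing (1996), 296--303.

\end{thebibliography}
\end{document}
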